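# Hyperbolic boundary value problems and multidimensional shocks at the critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quasilinear hyperbolic boundary value problems satisfying the uniform Kreiss–Lopatinskii condition are well posed in Hadamard's sense in $H^s$ for every real $s>d/2+1$, and in the critical space $B^{d/2+1}_{2,1}$. We prove the same for Majda's uniformly stable shock fronts. The data may be large, no derivative is lost, and solutions are unique in the Lipschitz class. The index $d/2+1$ cannot be lowered, even for gas dynamics.

## 1. Introduction

The Cauchy problem for a symmetrizable quasilinear system in $\mathbb R^d$ is well posed, with continuous dependence on the data, in $H^s$ for $s>d/2+1$ [Ka]. It can also be solved in $B^{d/2+1}_{2,1}$ (see [BCD, Ch. 4]). The known results for boundary value problems and shocks are weaker.

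* Under the uniform Kreiss–Lopatinskii condition [Kr], the quasilinear theorem was announced by Rauch and Massey [RM] and proved by Mokrane [Mo]; see [BS, Ch. 11]. It gives $H^m$ solutions from $H^{m+1/2}$ data, where $m$ is an integer greater than $d/2+1$. For $d=2,3$ the data must therefore lie at least in $H^{7/2}$.
* Majda [Ma] constructed uniformly stable shocks. Métivier [Me2] lowered the regularity and proved a Lipschitz continuation criterion; see also [BS, Ch. 12]. These results also use integer indices and lose half a derivative.
* Iguchi and Lannes [IL] discuss these drawbacks and remove the loss in one space dimension, for $2\times2$ systems and integers $m\ge2$. Integer-order results without loss are also known for dissipative boundary conditions, for example [Sc].
* Audiard [Au] proved sharp $H^s$ regularity for all real $s\ge0$, with a nonlocal compatibility condition at half-integers. His theorem concerns linear problems with smooth coefficients.

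We show that both nonlinear problems are well posed at the regularity of the Cauchy problem. To my knowledge, for $d\ge2$ the range of indices, the absence of loss and the continuity of the flow in the data space are new in this generality.

There are two main steps. First, rough compatible data are approximated by smooth data that are compatible to all orders and obey the bounds of a Littlewood–Paley truncation. This is a quantitative, nonlinear form of Audiard's correction of the boundary datum. It makes available the Bona–Smith argument with Tao's frequency envelopes, as developed in [IT, ABITZ]. Second, an auxiliary acoustic wave turns Majda's free boundary problem into an ordinary Kreiss problem.

We treat half-spaces and fronts that are graphs. Characteristic and weakly stable problems are not considered.

## 2. Results

Let $d\ge2$, $x=(y,z)\in\mathbb R^{d-1}\times\mathbb R$ and $\Omega=\{z>0\}$. Put $Q_T=(0,T)\times\Omega$, $\Sigma_T=(0,T)\times\mathbb R^{d-1}$ and $\Sigma=\Sigma_\infty$. Write $B^s=B^s_{2,q}$, so that $B^s=H^s$ when $q=2$. Spaces on domains are defined by restriction. Except in Theorem C, we assume
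$$
s>\tfrac d2+1,\quad 1\le q<\infty,\qquad\text{or}\qquad s=\tfrac d2+1,\quad q=1. \tag{1}
$$

### 2.1. Boundary value problems

With $L_a=\partial_t+\sum_{i=1}^d A_i(a)\partial_i$, consider
$$
L_uu=F(u)\ \text{ in }Q_T,\qquad b(u)|_{z=0}=g,\qquad u|_{t=0}=u_0. \tag{2}
$$
Here $A_i,F,b$ are smooth on an open set $\mathcal U\subset\mathbb R^N$, with $F(0)=0$ and $b(0)=0$. The allowed boundary states form an open set $\mathcal V$, with $0\in\mathcal V\subset\mathcal U$, on which $A_d$ is invertible.

The *control* $\langle a\rangle$ of a function $a$ on $\Omega$ is the least $K\in[1,\infty]$ such that
$$
\|a\|_{W^{1,\infty}}\le K,\qquad \operatorname{dist}(a,\mathcal U^c)\ge 1/K,\qquad \operatorname{dist}(a|_{z=0},\mathcal V^c)\ge1/K .
$$
We write $v\in X_T$ if $v\in C([0,T];L^2(\Omega))$ and $v|_{z=0}\in L^2(\Sigma_T)$. The $X_T$ norm is the sum of these two norms. Solutions have traces because the boundary is noncharacteristic. A *Lipschitz solution* of (2) is a solution in $X_T$ with $\sup_t\langle u(t)\rangle<\infty$.

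Our only hypothesis is linear well-posedness.

**(H)** Suppose $T\le K$, $\langle a(t)\rangle\le K$ and $|\partial_ta|\le K$. For all $L^2$ data, the problem $L_av=f$, $Db(a)v|_{z=0}=h$, $v(0)=v_0$ has a unique solution in $X_T$, and
$$
\|v\|_{X_T}\le C_K\big(\|v_0\|_{L^2}+\|f\|_{L^2(Q_T)}+\|h\|_{L^2(\Sigma_T)}\big).
$$
If $a,f,h\in H^\infty$, $v_0=0$, and $f,h$ vanish to infinite order at $t=0$, then $v\in H^\infty(Q_T)$.

For a constant state $a$, $\operatorname{Re}\tau>0$ and $\eta\in\mathbb R^{d-1}$, the *stable subspace* consists of the values $v(0)$ of solutions $e^{\tau t+i\eta\cdot y}v(z)$ of $L_a$ that decay as $z\to\infty$. We quote the following result.

**Linear theorem** (Kreiss, Majda, Mokrane, Métivier). *Suppose the system is Friedrichs symmetrizable and block diagonal, each block having characteristics of constant multiplicity. Suppose that for $a\in\mathcal V$ the number of components of $b$ equals the number of positive eigenvalues of $A_d(a)$, and that $|Db(a)e|\ge c|e|$ on all stable subspaces, with $c>0$ locally uniform in $a$. Then (H) holds.*

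Such systems satisfy Majda's block structure condition [Me1, MZ]. For the $L^2$ theory with Lipschitz coefficients see [Mo], [Me2, §§2–3], [BS, Ch. 9] and [Me3]. For the regularity assertion see also [RM] and [Au, §3]. Where a source imposes the boundary hypotheses on all values of $a$, apply it in a thin boundary strip and patch with the Cauchy problem by a partition of unity in $z$.

**Compatibility.** Use the equation to write $\partial_t^kb(u)=G_k[u]$ in terms of spatial derivatives. For $(u_0,g)\in B^s(\Omega)\times B^s(\Sigma)$ with $\langle u_0\rangle<\infty$, define the *residuals*
$$
R_k(y,z)=(\partial_t^kg)(z,y)-G_k[u_0](y,z).
$$
They belong to $B^{s-k}$ for $k<s$ (Lemma 6). The data are *compatible* if:

* **(C1)** $R_k|_{z=0}=0$ for all integers $0\le k<s-\frac12$.
* **(C2)** If $k=s-\frac12$ is an integer, the sequence $\omega_j=2^{j/2}\|R_k\|_{L^2(\{0<z<2^{-j}\})}$, $j\ge0$, belongs to $\ell^q$.

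Put $\omega=0$ when $s-\frac12\notin\mathbb N$. The conditions (C1) are the classical necessary ones. For $q=2$, (C2) reads $\int_{z<1}|R_k|^2z^{-1}dx<\infty$. This is Audiard's condition, which is already needed for the transport equation.

Compatible data *converge* if they converge in $B^s\times B^s$ and their sequences $\omega$ converge in $\ell^q$.

**Theorem A.** *Assume (1) and (H), and let $(u_0,g)$ be compatible.*

**(a)** *Problem (2) has a Lipschitz solution for some $T>0$. Lipschitz solutions are unique.*

**(b)** *Any Lipschitz solution on $[0,T]$ with these data satisfies*
$$
u\in C([0,T];B^s(\Omega)),\qquad u|_{z=0}\in B^s(\Sigma_T).
$$
*The data $(u(t_0),g(t_0+\cdot))$ are compatible for every $t_0\in[0,T]$.*

**(c)** *A solution on $[0,T)$, $T<\infty$, with $\sup_{t<T}\langle u(t)\rangle<\infty$ extends beyond $T$.*

**(d)** *If $u$ exists on $[0,T]$ and compatible data converge to $(u_0,g)$, then their solutions eventually exist on $[0,T]$ and converge to $u$ in the spaces of (b).*

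### 2.2. Shock fronts

Consider $\partial_tu+\sum_{i=1}^d\partial_if_i(u)=0$, with smooth fluxes on an open set $\mathcal O\subset\mathbb R^N$. Assume that the system is Friedrichs symmetrizable with constant multiplicities, and put $A_i=Df_i$.

A shock consists of solutions $u^\pm$ on $\{\pm(z-\psi(t,y))>0\}$ that satisfy the Rankine–Hugoniot condition $\mathcal B(u^+,u^-,\nabla\psi)=0$ on the front. Here $\nabla\psi=\nabla_{t,y}\psi$ and, with brackets denoting jumps,
$$
\mathcal B(u^+,u^-,p)=p_0[u]+\sum_{i=1}^{d-1}p_i[f_i(u)]-[f_d(u)].
$$
Put $A_*(u,p)=A_d(u)-p_0I-\sum_{i=1}^{d-1}p_iA_i(u)$. The functions $w^\pm(t,y,z)=u^\pm(t,y,\psi\pm z)$ solve
$$
\partial_tw^\pm+\sum_{i=1}^{d-1}A_i(w^\pm)\partial_iw^\pm\pm A_*(w^\pm,\nabla\psi)\partial_zw^\pm=0\quad\text{in }Q_T. \tag{3}
$$

Let $\mathcal S$ be the set of triples $(u^+,u^-,p)$ that are *uniformly stable* in Majda's sense. This means that the matrices $\pm A_*(u^\pm,p)$ are invertible, that they have $N-1$ positive eigenvalues in total, and that
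$$
\big|D\mathcal B\,(e^+,e^-,\varphi(\tau,i\eta))\big|\ge c\big(|e^+|+|e^-|+|\varphi||(\tau,\eta)|\big) \tag{4}
$$
for all $\operatorname{Re}\tau>0$, all $\eta$, all $\varphi\in\mathbb C$, and all $e^\pm$ in the stable subspaces of (3) frozen at the triple. The set $\mathcal S$ is open and $c$ is locally uniform. For the full Euler equations of a polytropic ideal gas, all Lax shocks are uniformly stable [Ma, BS].

Fix a planar shock $(\bar u^+,\bar u^-,0)\in\mathcal S$ with $\mathcal B=0$, as the state at infinity. A *Lipschitz shock* on $[0,T]$ is a shock with
$$
\psi\in W^{2,\infty}\cap H^1(\Sigma_T),\qquad w^\pm-\bar u^\pm\in W^{1,\infty}(Q_T)\cap X_T,
$$
whose states lie in a compact subset of $\mathcal O$ and whose triples on the front lie in a compact subset of $\mathcal S$.

The data are $\psi_0\in B^{s+1/2}(\mathbb R^{d-1})$ and the restrictions to the two sides of functions $u_0^\pm\in\bar u^\pm+B^s(\mathbb R^d)$. These restrictions are assumed to take values in a compact subset of $\mathcal O$.

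A *trial front* is a function $\Psi\in B^{s+1}(\mathbb R^d_{t,y})$ with $\Psi(0)=\psi_0$. Given one, compute $\partial_t^k\mathcal B(w^+,w^-,\nabla\Psi)$, eliminating time derivatives of $w^\pm$ by (3) with $\psi=\Psi$. In the result, evaluate $w_0^\pm$ and its derivatives at $(y,z)$, and the derivatives of $\Psi$ at $(t,y)=(z,y)$. This defines residuals $R_k(y,z)$.

The data are *compatible and uniformly stable* if, for some trial front, (C1) and (C2) hold and $(w_0^+,w_0^-,\nabla\Psi)|_{t=z=0}$ takes values in $\mathcal S$. Here (C1) is Majda's requirement that the jump condition hold in the sense of Taylor expansions at $t=0$.

Convergence of data means convergence of $(u_0^\pm-\bar u^\pm,\psi_0)$ in $B^s\times B^{s+1/2}$. When $s-\frac12\in\mathbb N$, we also require convergence of the trial fronts in $B^{s+1}$ and of $\omega$ in $\ell^q$.

**Theorem B.** *Assume (1), and let the data be compatible and uniformly stable.*

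**(a)** *They generate a Lipschitz shock for some $T>0$. Lipschitz shocks are unique.*

**(b)** *For any Lipschitz shock on $[0,T]$ with these data, $u^\pm$ have extensions across the front such that*
$$
u^\pm-\bar u^\pm\in C([0,T];B^s(\mathbb R^d)),\qquad w^\pm|_{z=0}-\bar u^\pm\in B^s(\Sigma_T),\qquad \psi\in B^{s+1}(\Sigma_T).
$$
*In particular $\psi\in C([0,T];B^{s+1/2})$.*

**(c)** *A shock on $[0,T)$, $T<\infty$, extends beyond $T$ if $\nabla_xu^\pm$ stay bounded and its states and triples stay in compact subsets of $\mathcal O$ and $\mathcal S$.*

**(d)** *If the shock exists on $[0,T]$ and compatible data converge to its data, then their shocks eventually exist on $[0,T]$. With suitable extensions, they converge in the spaces of (b).*

### 2.3. Sharpness

**Theorem C.** *Consider the full Euler equations of a polytropic gas in dimension $d=2$ or $3$, with unknown $U$ consisting of pressure, velocity and entropy. Let $1<s<d/2+1$, and let $\mathcal K$ be a compact neighbourhood of a constant state $\bar U$, away from vacuum. For every $\varepsilon>0$ there is $U_0\in\bar U+C_c^\infty$, with $\|U_0-\bar U\|_{B^s\cap L^\infty}<\varepsilon$, such that no $\mathcal K$-valued solution $U\in\bar U+C([0,\varepsilon];B^s(\mathbb R^d))$ with datum $U_0$ satisfies $\|U(\varepsilon)-\bar U\|_{B^s}\le1/\varepsilon$.*

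Such a perturbation can be placed far from a planar shock, where it does not affect compatibility. By finite speed of propagation, Theorem B(d) therefore fails in gas dynamics for $d/2<s<d/2+1$.

## 3. Dyadic preliminaries

Fix an integer $m>s+d+1$. Fix $\delta\in(0,\frac12)$ smaller than the distance from $s$ to $\frac12\mathbb Z\setminus\{s\}$.

Let $\mathsf E$ be Stein's extension operator from a half-space or strip to $\mathbb R^d$. Let $\Delta_j$ be the Littlewood–Paley blocks, and let $S_jf$ be the restriction of the smooth truncation of $\mathsf Ef$ to frequencies $\lesssim2^j$. Put
$$
\mathcal N_j(f,\tilde f)=2^{js}\|\tilde f-f\|_{L^2}+2^{j(s-m)}\|\tilde f\|_{H^m}.
$$
Bernstein's inequalities give
$$
2^{js}\|\Delta_j\mathsf Ef\|_{L^2}\lesssim\mathcal N_j(f,\tilde f),\qquad \|f\|_{W^{1,\infty}}\lesssim2^{j(d/2+1-s)}\mathcal N_j(0,f). \tag{5}
$$

An *envelope* is a sequence $c\in\ell^q(\mathbb N)$ with $c_0\ge1$ and $c_j\le2^{\delta|j-i|}c_i$. A family of envelopes is *tight* if it is relatively compact in $\ell^q$. By (1),
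$$
\sum_{j\ge J}2^{j(d/2+1-s)}c_j\longrightarrow0\quad(J\to\infty), \tag{6}
$$
uniformly on tight families.

The first inequality in (5) gives a **convergence principle**. Suppose $f_n\to f$ in $L^2$ and $\mathcal N_j(f_n,f_n^j)\lesssim c_j^n$ for $j\ge J$, with $(c^n)$ tight. Then the high-frequency tails are uniformly small, so $f_n\to f$ in $B^s$.

A *regularization* of $f$ with envelope $c$ is a sequence $(f^j)_{j\ge j_0}$ in $H^\infty$ such that
$$
\|f^j-f\|_{L^2}\lesssim c_j2^{-js},\qquad \|f^j\|_{H^l}\lesssim_l c_j2^{j(l-s)}\quad\text{for all integers }l>s.
$$
By interpolation and summation, it converges in $W^{1,\infty}$ and satisfies
$$
\|f^{j+1}-f^j\|_{H^l}\lesssim_l c_j2^{j(l-s)}\quad(l\ge0),\qquad \|\partial^\alpha f^j\|_{L^\infty}\lesssim_\alpha2^{j|\alpha|}. \tag{7}
$$
For $f\in B^s$, the sequence $S_jf$ is a regularization with envelope
$$
c_j=2^{-\delta j}+\sum_i2^{-\delta|i-j|}2^{is}\|\Delta_i\mathsf Ef\|_{L^2}.
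$$
This envelope depends continuously on $f$, so convergent sequences have tight envelopes.

**Lemma 1.** *There is $C_*\ge2$ such that, for $j\ge j(K)$, the bounds $\langle f\rangle\le K$ and $\mathcal N_j(f,\tilde f)\le1$ imply $\langle\tilde f\rangle\le C_*K$.*

*Proof.* The function $\tilde f-S_jf=S_j(\tilde f-f)+(1-S_j)\tilde f$ is $O(1)$ in $W^{1,\infty}$ and $O(2^{-j})$ in $L^\infty$. Also $\|S_jf\|_{W^{1,\infty}}\lesssim K$ and $\|S_jf-f\|_{L^\infty}\lesssim2^{-j}K$. ∎

**Lemma 2.** *Fix $\kappa\ne0$. For $\phi$ on $\mathbb R^d$ with $\|\partial_z\phi\|_{L^\infty}<|\kappa|/2$, let $\Theta(y,z)=(y,\kappa z+\phi(y,z))$. The maps $(f,\phi)\mapsto f\circ\Theta^{\pm1}$ take regularizations to regularizations with the same envelope. They are continuous from $B^s\times B^s$ to $B^s$.*

*Proof.* On sets bounded in $W^{1,\infty}$, the maps $\Theta$ are uniformly bi-Lipschitz, and $|\Theta_1^{-1}-\Theta_2^{-1}|\lesssim|\phi_1-\phi_2|\circ\Theta_2^{-1}$. So both maps in the statement are Lipschitz for the $L^2$ norms.

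A derivative of order $l\ge1$ of $f\circ\Theta^{\pm1}$ is a sum of products, with bounded coefficients, of factors $\partial^{\beta_i}\nabla f$ and $\partial^{\beta_i}\nabla\phi$, possibly composed with $\Theta^{\pm1}$. Here $\sum|\beta_i|=l-1$. The Hölder and Gagliardo–Nirenberg inequalities give
$$
\|f\circ\Theta^{\pm1}\|_{H^l}\lesssim_l\|f\|_{H^l}+\|\phi\|_{H^l}.
$$
This proves the first assertion. The convergence principle gives the second. ∎

## 4. Stability and smooth solutions

**Passive unknowns.** For the application to shocks, we allow in §§4–6 a splitting $u=(u^\sharp,u^\flat)$ of the following kind. The interior equations for $u^\sharp$ do not involve $u^\flat$, and $u^\flat$ solves a separate linear system with constant coefficients. Moreover $b(u)=b^\sharp(u^\sharp)+Mu^\flat$ with $M$ constant, and $\mathcal U,\mathcal V$ do not restrict $u^\flat$.

In this case $\langle u\rangle$ is computed from $u^\sharp$ alone. Thus the *passive* part $u^\flat$ of a Lipschitz solution is only required to lie in $X_T$. The coefficients in (H) depend only on $a^\sharp$.

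**Lemma 3.** *Let $u,\tilde u$ be Lipschitz solutions on $[0,T]$, $T\le K$, with controls at most $K$. If*
$$
\mathcal D=\|u_0-\tilde u_0\|_{L^2}+\|g-\tilde g\|_{L^2(\Sigma_T)}
$$
*is small enough in terms of $K$, then $\|u-\tilde u\|_{X_T}\le C_K\mathcal D$. In particular, Lipschitz solutions are unique.*

*Proof.* The difference $v=u-\tilde u$ satisfies $L_uv=O(|v^\sharp|)$, and $Db(u)v=g-\tilde g+O(|v^\sharp|^2)$ on the boundary. By (H),
$$
\|v\|_{X_t}\le C\big(\mathcal D+\|v\|_{L^2(Q_t)}+\|v^\sharp\|_{L^\infty(Q_t)}\|v\|_{X_t}\big).
$$
The Lipschitz bound gives $\|v^\sharp\|_{L^\infty(Q_t)}\le C\|v\|_{X_t}^{2/(d+2)}$. As long as $\|v\|_{X_t}$ is small, the last term is absorbed and Gronwall's lemma gives the estimate. Continuity in $t$ completes the proof. ∎

**Lemma 4.** *A solution $u\in H^\infty(Q_T)$ with $T\le K$ and control at most $K$ satisfies, for every integer $l\ge1$,*
$$
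\sup_t\|u(t)\|_{H^l}+\|u|_{z=0}\|_{H^l(\Sigma_T)}\le C_{K,l}\big(\|u_0\|_{H^l}+\|g\|_{H^l(\Sigma_T)}\big).
$$

*Proof.* Suppose first that there is no passive part. Let $\mathcal M_k$ be the class of finite sums of functions $\phi(z,u)$ with $\phi(z,0)=0$ and of monomials
$$
\phi(z,u)\,\partial_x^{\alpha_1}u\cdots\partial_x^{\alpha_r}u,\qquad r\ge1,\quad|\alpha_i|\ge1,\quad 1+\sum_i(|\alpha_i|-1)\le k.
$$
The coefficients are smooth, with bounds uniform in $z$. By the Gagliardo–Nirenberg inequality for $\nabla u$, an element of $\mathcal M_k$ has $L^2(\Omega)$ norm at most $C_K\|u(t)\|_{H^k}$.

Spatial derivatives map $\mathcal M_k$ to $\mathcal M_{k+1}$. By the equation, so does $\partial_t$. Also $\mathcal M_k\mathcal M_{k'}\subset\mathcal M_{k+k'-1}$ for $k,k'\ge1$.

Let $Z=(\partial_t,\partial_y,\frac z{1+z}\partial_z)$. For $|\alpha|\le l$, these rules and the Leibniz formula give
$$
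L_uZ^\alpha u\in\mathcal M_l,\qquad Z^\alpha b(u)-Db(u)Z^\alpha u\in\mathcal M_{l-1}.
$$
The second expression is bounded in $H^1(\Omega)$ by $C\|u(t)\|_{H^l}$, so its trace obeys the same bound in $L^2$. Hence (H) yields
$$
\sum_{|\alpha|\le l}\|Z^\alpha u\|_{X_t}^2\le C\Big(\|u_0\|_{H^l}^2+\|g\|_{H^l}^2+\int_0^t\|u\|_{H^l}^2\Big). \tag{8}
$$

The matrix $A_d(u)$ has a bounded inverse in a strip $z\le\rho(K)$. For a space-time derivative $\partial^\gamma$ of order $k-1$,
$$
A_d\partial_z\partial^\gamma u=-\partial_t\partial^\gamma u-\sum_{i<d}A_i\partial_i\partial^\gamma u+L_u\partial^\gamma u,\qquad L_u\partial^\gamma u\in\mathcal M_{k-1}.
$$
In the strip, this identity removes normal derivatives one at a time. Outside it, the fields $Z$ generate all derivatives. Therefore
$$
\|u(t)\|_{H^k}\le C\sum_{|\alpha|\le k}\|Z^\alpha u(t)\|_{L^2}+C\|u(t)\|_{H^{k-1}}.
$$
Induction on $k$, (8) and Gronwall's lemma give the result.

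A passive part adds only linear interior commutators of order at most $l$, and no boundary commutator. The same proof applies. ∎

We call $(u_0,g)$ *smooth data* if both are in $H^\infty$, $\langle u_0\rangle<\infty$, and $R_k|_{z=0}=0$ for every $k$.

**Lemma 5.** *Smooth data have a maximal solution on an interval $[0,T^*)$, which belongs to $H^\infty(Q_T)$ for $T<T^*$. If $T^*<\infty$, its control is unbounded.*

*Proof.* We use the classical iteration. Put $k_0=d+4$. By Borel's lemma, choose $u^{(0)}\in H^\infty(Q_1)$ having the Taylor series at $t=0$ of the formal solution. Its $H^{k_0+1}$ norm can be bounded in terms of $\langle u_0\rangle$ and a fixed Sobolev norm of $u_0$.

Given $a=u^{(n)}$ with this Taylor series, let $v=u^{(n+1)}$ solve
$$
L_av=F(a),\qquad \big(b(a)+Db(a)(v-a)\big)|_{z=0}=g,\qquad v(0)=u_0.
$$
The data of the problem for $v-a$ vanish to infinite order at $t=0$. So $v\in H^\infty$ by (H), and $v$ has the same Taylor series.

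Put
$$
e_k(v)=\sum_{|\alpha|\le k}\|\partial_{t,x}^\alpha v(t)\|_{L^2}^2,\qquad \nu_k(v)=\sum_{|\alpha|\le k}\|Z^\alpha v\|_{X_t}^2.
$$
Let $k\ge k_0$. Suppose that $a$ obeys the bounds in (H) and that $e_{k-1}(a),e_{k-1}(v)\le R$ on $[0,t]$. In a product of derivatives of total order at most $k+1$, all factors but the highest have order at most $(k+1)/2<k-1-d/2$, and so are bounded. The computation of Lemma 4 then gives
$$
\begin{aligned}
e_k(v)&\le C(1+\nu_k(v)),\\
\nu_k(v)&\le C+C\int_0^t\big(e_k(v)+e_k(a)\big)+C_0\|v-a\|_{L^\infty(Q_t)}^2\,\nu_k(a).
\end{aligned} \tag{9}
$$
The last term comes from $D^2b(a)(Z^\alpha a,v-a)$, the only boundary error containing a derivative of order $k$. The constant $C$ depends on $k,K,R$ and the data, while $C_0$ depends only on $K$.

Take $k=k_0$ and $R=1+\sup_t e_{k_0-1}(u^{(0)})$. The bound $e_{k_0-1}\le R$ controls the Lipschitz norm of an iterate and keeps it within $O(T)$ of $u_0$ in $L^\infty$. For small $T$, this fixes $K$ and gives $C_0\|v-a\|_{L^\infty}^2\le\frac14$.

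Choose $\Lambda$ large and then $T$ small. By (9), the inequality $|\frac d{dt}e_{k_0-1}|\lesssim e_{k_0}$ and continuity in time, the bounds
$$
e_{k_0-1}\le R,\qquad \nu_{k_0}\le\Lambda,\qquad e_{k_0}\le C(1+\Lambda)
$$
pass from $a$ to $v$.

For $k>k_0$, argue by induction on $k$. By (9), the functions $y_n=\nu_k(u^{(n)})$ satisfy
$$
y_{n+1}\le C+C\int_0^t(y_{n+1}+y_n)+\tfrac14y_n.
$$
Hence $\sup_te^{-\lambda t}y_n$ is bounded in $n$ for large $\lambda$. The iterates are thus bounded in every $H^k(Q_T)$, with the same $T$.

The differences $r_n=u^{(n+1)}-u^{(n)}$ solve linear problems with interior source $O(|r_{n-1}|)$ and boundary source $O(|r_{n-1}|^2)$. So $\|r_n\|_{X_T}\le C\sqrt T\|r_{n-1}\|_{X_T}$, and the iteration converges for small $T$.

The time obtained depends only on $\langle u_0\rangle$ and finitely many Sobolev norms of the data. By Lemma 4, the solution can therefore be continued as long as its control stays bounded. ∎

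## 5. Regularizing compatible data

For $k\ge0$, let $\mathcal R_k[U]$ be a finite sum of terms $\phi(U)\partial^{\alpha_1}U\cdots\partial^{\alpha_r}U$ with $\sum|\alpha_i|\le k$. Assume that $\mathcal R_k[0]=0$ and that the coefficients are smooth on a fixed open set.

**Lemma 6.** *Let $U\in B^s(\Omega)$ take values in a compact subset of that set. For $k<s$, the function $R_k=\mathcal R_k[U]$ belongs to $B^{s-k}$ and depends continuously on $U$.*

*Suppose that the $R_k$ satisfy (C1) and (C2). Let $U^j$ be a regularization of $U$ with an envelope $c\ge\omega$. Then for large $j$ there is $h^j\in H^\infty(\Sigma)$ such that*
$$
\partial_t^kh^j|_{t=0}=\mathcal R_k[U^j]|_{z=0}\quad\text{for all }k\ge0,\qquad \mathcal N_j(0,h^j)\lesssim c_j.
$$

*Proof.* Put $R_k^j=\mathcal R_k[U^j]$. For large $j$, the segment joining $U^j$ to $U^{j+1}$ stays in a fixed compact subset of the domain of the coefficients. The Leibniz formula and (7) give
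$$
\|R_k^{j+1}-R_k^j\|_{H^l}\lesssim\sum_{i\le k+l}2^{j(k+l-i)}\|U^{j+1}-U^j\|_{H^i}\lesssim c_j2^{j(k+l-s)}. \tag{10}
$$
For $k<s$, the sequence $R_k^j$ therefore converges in $H^\sigma$ for every $\sigma<s-k$. Its limit is $R_k$, by almost everywhere convergence along a subsequence. Summing (10) and applying (5) and the convergence principle with index $s-k$ proves the first assertion.

Let $\epsilon_k^j=R_k^j|_{z=0}$. We claim that
$$
\|\epsilon_k^j\|_{H^l}\lesssim c_j2^{j(k+l+1/2-s)}\qquad(k<m,\ 0\le l\le m). \tag{11}
$$
The increments $\epsilon_k^{j+1}-\epsilon_k^j$ satisfy this bound, by (10) and the trace inequality $\|f|_{z=0}\|_{H^l}^2\lesssim\|f\|_{H^l}\|f\|_{H^{l+1}}$. By interpolation it suffices to prove (11) for $l=m$ and $l=0$. There are three cases.

* If $l=m$, or if $l=0$ and $k>s-\frac12$, the exponent is positive. Sum the increments below $j$.
* If $l=0$ and $k<s-\frac12$, then $\epsilon_k^j\to0$ by (C1). Sum the increments above $j$.
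* If $l=0$ and $k=s-\frac12$, then (10) gives $\|R_k^j-R_k\|_{L^2}\lesssim c_j2^{-j/2}$ and $\|R_k^j\|_{H^1}\lesssim c_j2^{j/2}$. Hence
$$
\|\epsilon_k^j\|_{L^2}\le2^{j/2}\|R_k^j\|_{L^2(\{z<2^{-j}\})}+2^{-j/2}\|\partial_zR_k^j\|_{L^2}\lesssim\omega_j+c_j.
$$

This proves (11). Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and set
$$
h^j(t,y)=\sum_{k\ge0}\frac{t^k}{k!}\chi(\lambda_{k,j}t)\,\epsilon_k^j(y).
$$
Note that $\|\partial_t^i(t^k\chi(\lambda t))\|_{L^2}=C_{i,k}\lambda^{i-k-1/2}$.

For $k<m$ choose $\lambda_{k,j}=2^j$. By (11), these terms are $O(c_j2^{j(l-s)})$ in $H^l$ for $0\le l\le m$. For $k\ge m$ choose $\lambda_{k,j}$ so large that the $k$-th term has $H^k$ norm at most $2^{-k}c_j2^{-js}$. The series converges in every $H^l$ and has the required properties. ∎

The condition $c\ge\omega$ is arranged by adding $\sum_i2^{-\delta|i-j|}\omega_i$ to $c_j$. Along a convergent sequence of compatible data, the resulting envelopes are tight. The constants and the starting index in the proof are then uniform.

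Call data $\mathbf d=(u_0,g)$ with $\langle u_0\rangle<\infty$ *approximable with envelope $c$* if there are smooth data $\mathbf d^j$ such that
$$
\mathcal N_j(\mathbf d,\mathbf d^j)\le c_j\qquad(j\ge j_0).
$$

**Corollary 7.** *Data for (2) are compatible if and only if they are approximable. A convergent sequence of compatible data is approximable with tight envelopes and a common $j_0$.*

*Proof.* For compatible data, apply Lemma 6 to $U(y,z)=(u_0(y,z),g(z,y))$ and take $\mathbf d^j=(S_ju_0,S_jg-h^j)$.

Conversely, approximable data lie in $B^s$ by (5). Since $m>s+d+1$, the bound (10) holds for the residuals of $\mathbf d^j$ when $k\le s-\frac12$ and $l\le1$. These residuals have zero trace, so (C1) follows in the limit. For $k=s-\frac12$, Poincaré's inequality gives
$$
\omega_j\le2^{j/2}\|R_k-R_k^j\|_{L^2}+2^{-j/2}\|\partial_zR_k^j\|_{L^2}\lesssim c_j.\qquad∎
$$

## 6. Proof of Theorem A

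By Corollary 7, Theorem A follows from the next statement, which also allows passive unknowns.

**Proposition 8.** *Assertions (a)–(c) of Theorem A hold for approximable data. Assertion (d) holds for data that converge in $L^2$ and are approximable with tight envelopes and a common $j_0$.*

*Proof.* Let $\mathbf d$ be approximable. Suppose that it has a Lipschitz solution $u$ on every compact subinterval of $[0,T)$, with control at most $K$. We allow $T=0$, in which case we assume only $\langle u_0\rangle\le K$. Below, $\varepsilon$ is small and $J$ is large, depending on $K$ and $T$.

*Step 1. Let $\tilde{\mathbf d}$ be smooth data with $\mathcal N_J(\mathbf d,\tilde{\mathbf d})\le\varepsilon$. Then its solution $\tilde u$ exists beyond $T$ and has control at most $C_*K$ on $[0,T]$.*

The bound holds at $t=0$ by Lemma 1. On any initial subinterval of $[0,T)$ where $\langle\tilde u\rangle\le2C_*K$, Lemmas 3 and 4 give
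$$
\mathcal N_J(u(t),\tilde u(t))\le C\varepsilon\le1.
$$
Lemma 1 then improves the bound to $C_*K$. The claim follows by continuity and Lemma 5.

*Step 2. Let $u^j$ be the solution with data $\mathbf d^j$, and put $K_1=2C_*K$. Suppose that $u^J$ has control at most $K_1$ on $[0,T']$, where $T'\le T+1$, and that the sum in (6) is at most $\varepsilon$. Then every $u^j$, $j\ge J$, exists on $[0,T']$ with control at most $2K_1$.*

Assume this for the indices $J,\dots,j$. Consider an initial interval on which $\langle u^{j+1}\rangle\le3K_1$. There Lemmas 3 and 4 give
$$
\mathcal N_i\big(0,u^{i+1}(t)-u^i(t)\big)\le Cc_i\qquad(J\le i\le j),
$$
with $C$ independent of $i$ and $j$. By (5),
$$
\|u^{j+1}(t)-u^J(t)\|_{W^{1,\infty}}\le C\sum_{i\ge J}2^{i(d/2+1-s)}c_i\le C\varepsilon\le\frac1{2K_1}.
$$
Thus $\langle u^{j+1}\rangle\le2K_1$. Continuity and Lemma 5 complete the induction.

*Step 3. Existence, regularity and continuation.* Fix $J$ large. By Step 1, the hypothesis of Step 2 holds for some $T'>T$. The sequence $u^j$ then converges in $X_{T'}\cap C([0,T'];W^{1,\infty})$ to a Lipschitz solution. By uniqueness, the limit extends $u$. Lemmas 3 and 4 give
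$$
\sup_{t\le T'}\mathcal N_j\big(u(t),u^j(t)\big)+\mathcal N_j\big(u|_{\Sigma_{T'}},u^j|_{\Sigma_{T'}}\big)\le Cc_j\qquad(j\ge J). \tag{12}
$$
By (5), the trace belongs to $B^s$. By the convergence principle, $u$ is continuous in time with values in $B^s$.

This proves (a), (c) and the regularity in (b). Estimate (12) also shows that the data at time $t_0$ are approximable, hence compatible.

*Step 4. Continuous dependence.* Let $u$ exist on $[0,T]$, and let $\mathbf d_n\to\mathbf d$ as in the statement. By tightness, choose $J$ so that, for all $n$, we have $c_J^n\le\varepsilon/2$ and the sum in (6) is at most $\varepsilon$. For large $n$, convergence in $L^2$ then gives $\mathcal N_J(\mathbf d,\mathbf d_n^J)\le\varepsilon$.

Apply Step 1 to $\mathbf d_n^J$, and Step 2 to the sequence $(\mathbf d_n^j)_j$ with $T'=T$. The solutions $u_n$ exist on $[0,T]$, have control at most $2K_1$, and satisfy (12) with envelopes $c^n$ and a uniform constant.

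By Lemma 3, $u_n\to u$ in $X_T$. By (5) and (12), the high-frequency tails are small uniformly in $n$ and $t$. This proves (d). ∎

## 7. Proof of Theorem B

### 7.1. An auxiliary wave

For $W=(W_0,W')$, with $W'=(W_1,\dots,W_d)$, consider acoustics in a subsonic outflow:
$$
(\partial_t-\tfrac12\partial_z)W_0=\operatorname{div}W',\qquad(\partial_t-\tfrac12\partial_z)W'=\nabla_xW_0. \tag{13}
$$
This system is symmetric with constant multiplicities. Its normal matrix has eigenvalues $\frac12$, $-\frac32$ and $-\frac12$, the last with multiplicity $d-1$. So the boundary is noncharacteristic and the stable subspace is a line.

Substitution shows that the decaying solution is $e^{\tau t+i\eta\cdot y-\mu z}\,\mathbf r$, where
$$
\mu=\tfrac23\Big(\tau+\sqrt{4\tau^2+3|\eta|^2}\Big),\qquad \mathbf r=(\tau+\tfrac\mu2,\ i\eta,\ -\mu),
$$
and the square root has positive real part. Define $\Pi W=(W_0+\frac12W_d,W_1,\dots,W_{d-1})$. Then
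$$
\Pi\mathbf r=(\tau,i\eta),\qquad|\mathbf r|\lesssim|(\tau,\eta)|. \tag{14}
$$
Thus $\Pi$ maps the stable line onto the line of front gradients appearing in (4).

Let $\psi\in H^1(\mathbb R^d_{t,y})$ vanish for $t\le-2$. Define $W[\psi]$ by its Fourier–Laplace transform $e^{-\mu z}\mathbf r\,\hat\psi$ on $\operatorname{Re}\tau=1$. It solves (13), and $\Pi W[\psi]|_{z=0}=\nabla\psi$. By the Paley–Wiener theorem, its values up to time $t$ depend only on those of $\psi$ up to time $t$.

Plancherel's theorem and (14) bound the boundary trace of $e^{-t}\partial^\alpha W[\psi]$ in $L^2$ by $C\|\psi\|_{H^{|\alpha|+1}}$. The energy identity for (13) and density then give
$$
\|W[\psi]\|_{X_T}\lesssim\|\psi\|_{H^1},\qquad \|W[\psi](0)\|_{H^l}\lesssim_l\|\psi\|_{H^{l+1}}. \tag{15}
$$

### 7.2. The augmented problem

Fix a large $\kappa$. The unknown is $V=(v^+,v^-,P,W)$, where $P=(P_0,\dots,P_{d-1})$. The interior equations are (13) and
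$$
\partial_tv^\pm+\sum_{i=1}^{d-1}A_i(v^\pm)\partial_iv^\pm+\frac{A_*(v^\pm,P)}{\pm\kappa-P_0}\partial_zv^\pm=0,\qquad \partial_tP+\partial_zP=0. \tag{16}
$$
The boundary conditions are
$$
\mathcal B(v^+,v^-,P)=0,\qquad P-\Pi W=0. \tag{17}
$$
Let $\mathcal U=\{v^\pm\in\mathcal O,\ |P_0|<\kappa\}$, and let $\mathcal V$ be its subset where $(v^+,v^-,P)\in\mathcal S$. After subtracting the constant state $(\bar u^+,\bar u^-,0,0)$, which we do tacitly, this problem has the form (2) with $W$ passive.

**The augmented problem satisfies (H).** It is symmetrizable and block diagonal, with blocks of constant multiplicities. It has $(N-1)+d+1$ incoming modes and $N+d$ boundary conditions.

The equations for $v^\pm$ have the same stable subspaces as (3), since their frozen forms differ by a positive rescaling of $z$. A stable vector is therefore $(e^+,e^-,\dot P,\varphi\mathbf r)$, with $\dot P\in\mathbb C^d$ arbitrary. By (4) and (14),
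$$
\begin{aligned}
|D\mathcal B(e^+,e^-,\dot P)|+|\dot P-\varphi\Pi\mathbf r|
&\gtrsim|D\mathcal B(e^+,e^-,\varphi(\tau,i\eta))|+|\dot P-\varphi(\tau,i\eta)|\\
&\gtrsim|e^+|+|e^-|+|\varphi\mathbf r|+|\dot P|.
\end{aligned}
$$
This is the uniform Kreiss–Lopatinskii condition, so the linear theorem applies.

### 7.3. Equivalence with the shock problem

After a cutoff, the trial front $\Psi$ vanishes for $t\le-1$. We extend every front by $\Psi$ for $t<0$. The two problems are related by
$$
v^\pm=u^\pm\big(t,y,\psi(t-z,y)\pm\kappa z\big),\qquad P=(\nabla\psi)(t-z,y),\qquad W=W[\psi]. \tag{18}
$$
At $t=0$ this defines a datum $V_0$ that depends only on $u_0^\pm$, $\Psi$ and $\kappa$.

*From shocks to $V$.* Taking $e^\pm=0$ and $\operatorname{Re}\tau\to0$ in (4) shows that $[u],[f_1],\dots,[f_{d-1}]$ are linearly independent on $\mathcal S$. The jump condition therefore determines $\nabla\psi$ as a smooth function of the traces of $u^\pm$.

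For a Lipschitz shock, this and (C1) give $\nabla\psi(0)=\nabla\Psi(0)$. So the extended front lies in $W^{2,\infty}\cap H^1$. For $\kappa$ large in terms of $\|\psi\|_{W^{1,\infty}}$, the chain rule and (15) show that (18) is a Lipschitz solution of the augmented problem. No Lipschitz bound on $W$ is needed, because $W$ is passive.

Under the hypotheses of Theorem B(c), the traces of $w^\pm$ are uniformly Lipschitz in $(t,y)$, by (3). Hence so is $\nabla\psi$, and $V$ has bounded control on $[0,T)$.

*From $V$ to shocks.* Let $V$ be a solution with datum $V_0$ and the regularity of Theorem A(b). It is $C^1$. The curl of $W'$ vanishes initially and is transported by $\partial_t-\frac12\partial_z$. Backward characteristics of this field stay in $\Omega$, so the curl vanishes for all time. Equation (13) now gives
$$
\partial_tW_i=\partial_i(W_0+\tfrac12W_d),\qquad1\le i\le d.
$$
Consequently $P|_{z=0}=\Pi W|_{z=0}$ is the gradient of $\psi=\psi_0+\int_0^tP_0|_{z=0}$. The transport equation then yields $P=(\nabla\psi)(t-z,y)$.

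The function $\phi(t,y,z)=\psi(t-z,y)$ lies in $C_tL^2$, and $\nabla_x\phi\in C_tB^s$. Thus $\phi\in C_tB^{s+1}$. Evaluating at $t=T$ gives $\psi\in B^{s+1}(\Sigma_T)$.

Suppose that
$$
\sup_t\|\partial_z\mathsf E\phi(t)\|_{L^\infty}<\kappa/2. \tag{19}
$$
Put $\Theta^\pm=(y,\pm\kappa z+\mathsf E\phi)$ and
$$
u^\pm=\bar u^\pm+\big(\mathsf E(v^\pm-\bar u^\pm)\big)\circ(\Theta^\pm)^{-1}.
$$
By the chain rule and Lemma 2, this is a Lipschitz shock with the regularity of Theorem B(b). It depends continuously on $(V,\Psi)$.

Given a shock on $[0,T)$ with bounded $\nabla\psi$, or only the data if $T=0$, we choose $\kappa$ so that (19) holds. The inequality is strict, so it persists slightly beyond $T$ and for nearby solutions.

### 7.4. The augmented data are approximable

Put $u_0^{\pm,j}=\bar u^\pm+S_j(u_0^\pm-\bar u^\pm)$. Put $\Psi^j=\zeta(t)S_j\Psi$, where $\zeta$ is smooth, vanishes for $t\le-2$ and equals $1$ for $t\ge-1$. Then $\Psi^j$ and $\nabla\Psi^j$ are regularizations of $\Psi$ and $\nabla\Psi$.

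Define $V_0^j$ from $(u_0^{\pm,j},\Psi^j)$ by (18) at $t=0$. By Lemma 2 and (15), it is a regularization of $V_0$.

Choose $\theta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$, with $\|\theta'\|_{L^\infty}\|\psi_0\|_{L^\infty}<\frac12$. By the trace theorem and Lemma 2,
$$
U^j(y,z)=\Big(u_0^{\pm,j}\big(y,\theta(z)\Psi^j(0,y)\pm z\big)-\bar u^\pm,\ (\nabla\Psi^j)(z,y)\Big)
$$
is a regularization of the corresponding function $U$ built from $(u_0^\pm,\Psi)$. For $z<1$, the residuals of §2.2 have the form $\mathcal R_k[U]$ considered in §5. Let $h^j$ be given by Lemma 6.

We claim that the initial datum $V_0^j$ and the boundary datum $(h^j,0)$ are compatible to all orders. Solve the conservation law as a formal Taylor series in $t$, with data $u_0^{\pm,j}$ on the two sides of $\Psi^j(0)$. Insert these series and $\psi=\Psi^j$ in (18). The result is the formal solution of (13) and (16) with datum $V_0^j$. On the boundary it satisfies $P=\Pi W$. By the definition of the residuals, it also satisfies
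$$
\partial_t^k\mathcal B(v^+,v^-,P)|_{t=z=0}=\mathcal R_k[U^j]|_{z=0}=\partial_t^kh^j|_{t=0}\qquad(k\ge0).
$$
This proves the claim. Since $\mathcal N_j(0,h^j)\lesssim c_j$, the data $(V_0,0)$ are approximable.

Proposition 8 and §7.3 now give Theorem B(a)–(c). For uniqueness, use the same $\kappa$ for both shocks.

They also give (d), provided the trial fronts converge in $B^{s+1}$, because all the envelopes above are then tight. For half-integer $s$, this is part of the definition of convergence.

### 7.5. Choosing convergent trial fronts

Let $s-\frac12\notin\mathbb N$, and consider a convergent sequence of compatible data indexed by $n$. For $k<s-\frac12$,
$$
R_k|_{z=0}=\partial_t^{k+1}\Psi(0)\,[w_0]+\big(\text{terms determined by the data and by }\partial_t^i\Psi(0),\ i\le k\big).
$$
Since $[w_0]$ is bounded away from zero, (C1) determines the traces of order $i<s+\frac12$ of a compatible trial front. It imposes no other condition on that front. Denote these traces for the $n$-th datum by $\psi_{i,n}$.

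By the trace theorem, choose $\Psi_n\to\Psi$ in $B^{s+1}$ with $\Psi_n(0)=\psi_{0,n}$. Suppose that the traces of $\Psi_n$ are correct up to order $k<s-\frac12$. Let $R_{k,n}$ be the residual computed from $\Psi_n$ and the $n$-th datum. By the continuity assertions in Lemmas 2 and 6,
$$
\big(\partial_t^{k+1}\Psi_n(0)-\psi_{k+1,n}\big)[w_{0,n}]=R_{k,n}|_{z=0}\longrightarrow0\quad\text{in }B^{s-k-1/2}.
$$
The functions $[w_{0,n}]/|[w_{0,n}]|^2$ are, up to a constant, bounded in $B^{s-1/2}(\mathbb R^{d-1})$. They are therefore uniformly bounded multipliers on $B^{s-k-1/2}$. Hence the error in the trace of order $k+1$ tends to zero in that space.

A right inverse of the trace map corrects this error by a term tending to zero in $B^{s+1}$, without changing the lower traces. After finitely many steps we obtain compatible trial fronts converging to $\Psi$. This completes the proof of Theorem B. ∎

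## 8. Proof of Theorem C

We use the large Lagrangian deformation mechanism of Bourgain and Li [BL]. For related ill-posedness results, see [Lu] for incompressible flow, and [ACY] for compressible flow in $H^2(\mathbb R^3)$ and $H^{7/4}(\mathbb R^2)$.

Write $U=(p,\mathbf u,\sigma)$, with density $\rho=(pe^{-\sigma})^{1/\gamma}$. By Galilean invariance we may take $\bar{\mathbf u}=0$.

*A steady flow with unbounded deformation.* There are $\mathbf v\ne0$ and $\pi$ in $C_c^\infty(\mathbb R^d)$ such that
$$
\mathbf v\cdot\nabla\mathbf v+\nabla\pi=0,\qquad\operatorname{div}\mathbf v=0,\qquad\mathbf v\cdot\nabla\pi=0.
$$
For $d=2$ take a radial vortex. For $d=3$ this is Gavrilov's theorem [Ga].

Let $\Phi_t$ be the flow of $-\mathbf v$. We claim that $\sup_{t>0}\|D\Phi_t\|_{L^\infty}=\infty$. Otherwise, along a sequence $T\to\infty$, the averages $T^{-1}\int_0^T\Phi_t\,dt$ converge uniformly to a Lipschitz map $Y$. This map is constant on orbits, and $Y(x)=x$ where $\mathbf v=0$.

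Almost everywhere, therefore, $\det DY=0$ on $\{\mathbf v\ne0\}$ and $\det DY=1$ on $\{\mathbf v=0\}$. But $Y$ is the identity outside a ball $B$, so $\int_B\det DY=|B|$. This forces $\mathbf v=0$, a contradiction.

*A small compressible vortex.* Given $\Lambda$, choose $t_1$ with $\|D\Phi_{t_1}\|_{L^\infty}>2\Lambda$. For large $\lambda$, put $a=t_1\sqrt{\bar\rho}/(\varepsilon\lambda)$ and
$$
p^*=\bar p+a^2\pi(\lambda x),\qquad\sigma^*=\bar\sigma,\qquad\mathbf u^*=a(\rho^*)^{-1/2}\mathbf v(\lambda x).
$$
The density $\rho^*$ is constant on streamlines. Hence $U^*$ is an exact steady solution, and $\operatorname{div}\mathbf u^*=0$.

As $\lambda\to\infty$, the difference $U^*-\bar U$ is $O(\lambda^{s-d/2-1})$ in $B^s$ and $O(\lambda^{-1})$ in $L^\infty$. Let $X$ be the time-$\varepsilon$ flow of $-\mathbf u^*$. After dilation by $\lambda$, it converges in $C^1$ to $\Phi_{t_1}$. Fix $\lambda$ so that $\|U^*-\bar U\|_{B^s\cap L^\infty}<\varepsilon/2$ and $\|DX\|_{L^\infty}>2\Lambda$.

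*An entropy oscillation.* Choose a unit vector $\xi$ and $\phi\in C_c^\infty$ such that $|\nabla(\xi\cdot X)|>2\Lambda$ on the support of $\phi\circ X$. Normalize $\|\phi\|_{L^2}=c\varepsilon$. Obtain $U_0$ from $U^*$ by adding
$$
\vartheta_0=\nu^{-s}\phi(x)\cos(\nu\,\xi\cdot x)
$$
to the entropy. Interpolation between $L^2$ and $H^3$ gives $\limsup_{\nu\to\infty}\|\vartheta_0\|_{B^s\cap L^\infty}<\varepsilon/2$, for a small $c$ depending only on $d,s,q$.

Let $U$ be a solution as in the theorem. It is bounded and $U-\bar U$ is $H^1$ in space-time, so the chain rule applies. The relative entropy inequality [Da] gives
$$
\sup_{t\le\varepsilon}\|U(t)-U^*\|_{L^2}\le C\|U_0-U^*\|_{L^2}=O(\nu^{-s}),
$$
with $C$ depending only on $\mathcal K$, $U^*$ and $\varepsilon$.

Let $\vartheta=\sigma-\bar\sigma$, and let $\vartheta^*$ be the transport of $\vartheta_0$ by $\mathbf u^*$. Then
$$
(\partial_t+\mathbf u\cdot\nabla)(\vartheta-\vartheta^*)=-(\mathbf u-\mathbf u^*)\cdot\nabla\vartheta^*.
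$$
Since $\|\nabla\vartheta^*\|_{L^\infty}=O(\nu^{1-s})$, the $L^2$ estimate with weight $\rho$ gives
$$
\|\vartheta(\varepsilon)-\vartheta^*(\varepsilon)\|_{L^2}=O(\nu^{1-2s})=o(\nu^{-s}).
$$

The map $X$ preserves volume, so $\vartheta^*(\varepsilon)=\vartheta_0\circ X$ has $L^2$ norm $(c\varepsilon/\sqrt2+o(1))\nu^{-s}$. By nonstationary phase, its part at frequencies at most $\Lambda\nu$ is $O(\nu^{-\infty})$ in $L^2$. For large $\nu$, therefore,
$$
\|\vartheta(\varepsilon)\|_{B^s}\gtrsim(\Lambda\nu)^s\big\|1_{|D|>\Lambda\nu}\,\vartheta(\varepsilon)\big\|_{L^2}\gtrsim\varepsilon\Lambda^s,
$$
with constants depending only on $d,s,q$. Choosing $\Lambda$ large at the outset proves the theorem. ∎

## References

[ABITZ] T. Alazard, N. Burq, M. Ifrim, D. Tataru, C. Zuily, *Nonlinear interpolation and the flow map for quasilinear equations*, arXiv:2410.06909.

[ACY] X. An, H. Chen, S. Yin, *Low regularity ill-posedness and shock formation for 3D ideal compressible MHD*, arXiv:2110.10647; *The Cauchy problems for the 2D compressible Euler equations and ideal MHD system are ill-posed in $H^{7/4}(\mathbb R^2)$*, arXiv:2206.14003.

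[Au] C. Audiard, *On the sharp regularity of solutions to hyperbolic boundary value problems*, arXiv:2206.13293.

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[BL] J. Bourgain, D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).

[BS] S. Benzoni-Gavage, D. Serre, *Multidimensional Hyperbolic Partial Differential Equations*, Oxford University Press, 2007.

[Da] C. Dafermos, *The second law of thermodynamics and stability*, Arch. Rational Mech. Anal. 70 (1979).

[Ga] A. V. Gavrilov, *A steady Euler flow with compact support*, Geom. Funct. Anal. 29 (2019).

[IL] T. Iguchi, D. Lannes, *Hyperbolic free boundary problems and applications to wave-structure interactions*, arXiv:1806.07704.

[IT] M. Ifrim, D. Tataru, *Local well-posedness for quasi-linear problems: a primer*, Bull. Amer. Math. Soc. 60 (2023).

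[Ka] T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).

[Kr] H.-O. Kreiss, *Initial boundary value problems for hyperbolic systems*, Comm. Pure Appl. Math. 23 (1970).

[Lu] X. Luo, *Illposedness of incompressible fluids in supercritical Sobolev spaces*, arXiv:2404.07813.

[Ma] A. Majda, *The stability of multi-dimensional shock fronts* and *The existence of multi-dimensional shock fronts*, Mem. Amer. Math. Soc., nos. 275 and 281 (1983).

[Me1] G. Métivier, *The block structure condition for symmetric hyperbolic systems*, Bull. London Math. Soc. 32 (2000).

[Me2] G. Métivier, *Stability of multidimensional shocks*, in *Advances in the Theory of Shock Waves*, Birkhäuser, 2001.

[Me3] G. Métivier, *On the $L^2$ well posedness of hyperbolic initial boundary value problems*, Ann. Inst. Fourier 67 (2017), 1809–1863.

[Mo] A. Mokrane, *Problèmes mixtes hyperboliques non linéaires*, thesis, Université de Rennes 1, 1987.

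[MZ] G. Métivier, K. Zumbrun, *Hyperbolic boundary value problems for symmetric systems with variable multiplicities*, J. Differential Equations 211 (2005).

[RM] J. Rauch, F. Massey, *Differentiability of solutions to hyperbolic initial-boundary value problems*, Trans. Amer. Math. Soc. 189 (1974).

[Sc] S. Schochet, *The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit*, Comm. Math. Phys. 104 (1986).
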